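# Sheafy Tate rings are strongly sheafy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a Tate ring is sheafy if and only if it satisfies a purely algebraic bounded torsion condition, of the kind that defines bounded prisms. It follows that sheafiness passes to Tate algebras, to finite étale algebras, and to completions of all flat finitely presented algebras. The same holds for stable uniformity when the fibres are geometrically reduced. In particular, every space that is étale or smooth over an analytic adic space is an adic space.

## 1. Introduction

Throughout, $A$ is a complete Tate ring, $A_0$ is a ring of definition, $\varpi\in A_0$ is a topologically nilpotent unit of $A$, and $X=\operatorname{Spa}(A,A^+)$. The ring $A$ is *sheafy* if $\mathcal O_X$ is a sheaf. It is *uniform* if $A^\circ$ is bounded, and *stably uniform* if all its rational localizations are uniform. We answer three basic questions.

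1. Is a finite étale algebra over a sheafy ring sheafy?
2. Is a sheafy ring $A$ *strongly sheafy*, that is, is $A\langle T_1,\dots,T_n\rangle$ sheafy for all $n$?
3. Do these two operations preserve stable uniformity?

### Previous results

Kedlaya and Liu [KL, Remark 8.2.18] record that Question 1 is open, and that it is not even known whether a finite étale cover of an adic affinoid space is an adic space. They therefore impose the extra hypothesis "stably adic". Hansen and Kedlaya [HK] introduced strongly sheafy rings, and this has become a standard extra hypothesis; see [Za2, Appendix C] and [Ho].

To our knowledge, positive answers were known only for special classes of rings.

- Strongly noetherian rings, and rings with a noetherian ring of definition, are strongly sheafy [Hu2]. Zavyalov [Za1] unified and extended these cases.
- Sousperfectoid rings are stably uniform and are preserved by both operations [HK], [SW, §6.3]. See [HK] for the related class of diamantine rings.
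- Stably uniform rings are sheafy [BV], [Mi]. Plain uniformity passes to finite étale algebras [KL, §2.8], [NS, Corollary 4.8]. This does not answer Question 3, since even a uniform strongly sheafy ring need not be stably uniform [BiT].

### New results

Let $C$ be a finitely presented $A$-algebra and $t=(t_1,\dots,t_n)$ a tuple of algebra generators. Put
$$C_0=A_0[t]\subseteq C,\qquad \widehat C_t=\varprojlim_k C/\varpi^kC_0 .$$
If $C=A[T]/I$ with $T_i\mapsto t_i$, then $\widehat C_t$ is the quotient of $A\langle T\rangle$ by the closure of $I$. A module has *bounded $\varpi$-torsion* if a single power of $\varpi$ kills all its $\varpi$-power torsion.

**Theorem A.** *The following are equivalent.*

- **(a)** *$(A,A^+)$ is sheafy.*
- **(b)** *For every $n\ge0$, every finitely presented $A_0[T_1,\dots,T_n]$-module $M_0$ such that $M_0[1/\varpi]$ is flat over $A$ has bounded $\varpi$-torsion.*
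- **(c)** *For every flat finitely presented $A$-algebra $C$ and every generating tuple $t$, the ring $\widehat C_t$ is sheafy, for any ring of integral elements.*

**Theorem B.** *Let $A$ be stably uniform, and let $C$ be a flat finitely presented $A$-algebra with geometrically reduced fibres. Then $\widehat C_t$ is stably uniform for every generating tuple $t$.*

**Corollary C.**

1. *Every sheafy Tate ring is strongly sheafy, and every finite locally free algebra over it is sheafy.*
2. *Tate algebras and finite étale algebras over a stably uniform Tate ring are stably uniform.*
3. *Every preadic space that is étale or smooth over an analytic adic space is an adic space.*

Here "smooth" means locally étale over a relative polydisc. We make no claim about non-analytic Huber rings.

### Method

Our starting point is Yekutieli's theorem that bounded prisms give weakly proregular ideals [Ye, Theorem 0.7]. His idea is that *a regular element whose quotient has bounded torsion* can replace a noetherian hypothesis, and that the resulting condition can be verified *locally*, using flatness.

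We apply this idea to the regular element $S-f$ that governs a Laurent covering, with the analytic topology in place of the Zariski topology. Raynaud–Gruson flattening shows that the required torsion bound holds locally on $X$ for *every* Tate ring. Sheafiness is exactly what makes the bound global.

Bounded torsion has been used before to prove sheafiness under noetherian hypotheses, through a theorem of Fujiwara, Gabber and Kato; see [Za1]. The main new implication is (a)⇒(b). Theorem B needs a further argument, about supports of sections of a sheaf that measures non-uniformity.

## 2. Quoted results

For a rational subset $W\subseteq X$ write $A_W=\mathcal O_X(W)$. A presheaf on rational subsets is *acyclic* if its augmented Čech complex is exact for every finite rational covering of every rational subset. "Embedding" means topological embedding.

**(F1)** A continuous linear surjection of Banach $A$-modules is open [Hu2, Lemma 2.4], [He]. Hence a continuous injection with closed image is an embedding, and the functor $c_0$ of null sequences preserves exact complexes of Banach modules. Completion preserves a short exact sequence whose first map is an embedding and whose second map is open [Bo, III.2.12, Lemme 2]. (All our topologies are defined by countably many subgroups.)

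**(F2)** If $A$ is sheafy, then $\mathcal O_X$ is acyclic [KL, Theorem 2.4.23]. Conversely, $A$ is sheafy if the Laurent sequence
$$0\to\mathcal O(U)\to\mathcal O(U\{|f|\le1\})\oplus\mathcal O(U\{|f|\ge1\})\to\mathcal O(U\{|f|=1\})\to0$$
is exact for all rational $U$ and all $f\in\mathcal O(U)$. See [KL, Proposition 2.4.21] or the proof of [BV, Theorem 7].

**(F3)** A rational subset is unchanged by a small perturbation of its defining functions [Hu1, Lemma 3.10], and its denominator is bounded below on it by a power of $|\varpi|$. So, for any ring of integral elements, every rational subset of $\operatorname{Spa}\widehat C_t$ has the form $\{|f_1|,\dots,|f_r|\le|g|\}$ with $f_i,g\in C$ and $f_1$ a power of $\varpi$. Its ring is the completion of $C[1/g]$ for the generating tuple $(t,f_1/g,\dots,f_r/g)$.

**(F4)** (Flattening [RG, I.5.2.2], [SP, Tag 0815].) Let $M_0$ be a finitely presented $A_0[T]$-module with $M_0[1/\varpi]$ flat over $A$. There is an ideal $J=(a_1,\dots,a_r)\subseteq A_0$, containing a power of $\varpi$, with the following property. For each blow-up chart $R_i=A_0[J/a_i]\subseteq A_0[1/a_i]$, the quotient of $M_0\otimes_{A_0}R_i$ by its $a_i$-power torsion is flat over $R_i$ and finitely presented over $R_i[T]$.

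**(F5)** Let $C$ be flat and finitely presented over $A$. If $h\in C$ is a nonzerodivisor on every fibre over $\operatorname{Spec}A$, then $h$ is a nonzerodivisor and $C/hC$ is flat over $A$ [EGA, 11.3.7].

**(F6)** In the adic spectrum of a Tate pair $(B,B^+)$, a specialization preserves the support and shrinks the valuation ring, and every point has a rank one generalization [Hu1]. Consequently, if $|z|\le1$ at all rank one points, then $\varpi z\in B^+$.

## 3. Proof of Theorem A

Write $T=(T_1,\dots,T_n)$. A *lattice* in a finitely generated $A[T]$-module $M$ is the $A_0[T]$-span of a finite generating set. The multiples of a lattice by powers of $\varpi$ define a topology on $M$, which depends neither on the lattice nor on $A_0$. Linear maps are continuous and surjective ones are open. Let $\widehat M$ be the Hausdorff completion.

If $M$ is finitely presented, a *model* of $M$ is a finitely presented $A_0[T]$-module $M_0$ with $M_0[1/\varpi]\cong M$. Models exist, by clearing denominators. Any two admit maps in both directions whose composites are multiplication by a power of $\varpi$. So if one model has bounded $\varpi$-torsion, all do. We then call $M$ *torsion-bounded*.

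**Lemma 3.1.** *Let $0\to N\to P\to M\to0$ be an exact sequence of finitely generated $A[T]$-modules, with $M$ finitely presented. If $M$ is torsion-bounded, then $N\to P$ is an embedding. The converse holds if $P$ is free. In particular, torsion-boundedness does not depend on $A_0$.*

*Proof.* Suppose $P$ is free, with standard lattice $P_0$. Choose a lattice $N_0\subseteq N\cap P_0$. Then $P_0/N_0$ is a model of $M$ with torsion submodule $(N\cap P_0)/N_0$. This is killed by $\varpi^c$ if and only if $N\cap\varpi^cP_0\subseteq N_0$. Such a $c$ exists if and only if $N\to P$ is an embedding.

In general, choose a surjection $q:P'\to P$ with $P'$ finite free. The module $N'=q^{-1}(N)$ is finitely generated because $M$ is finitely presented. By the free case, for large $c$,
$$N\cap\varpi^cq(P'_0)=q(N'\cap\varpi^cP_0')\subseteq q(N_0').\qquad\square$$

For rational $W\subseteq X$, let $M_W$ be the $A_W[T]$-module $M\otimes_AA_W$. The next lemma does not assume sheafiness.

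**Lemma 3.2 (local bound).** *Let $M$ be a finitely presented $A[T]$-module that is flat over $A$. There is a finite rational covering $X=\bigcup X_i$ such that $M_W$ is torsion-bounded for every rational $W$ contained in some $X_i$.*

*Proof.* Apply (F4) to a model $M_0$. The $a_i$ generate the unit ideal of $A$, so the sets
$$X_i=\{|a_j|\le|a_i|\text{ for all }j\}$$
form a rational covering.

Let $\tau_i$ be the $a_i$-power torsion of $M_0\otimes_{A_0}R_i$, and let $M_i$ be the quotient by $\tau_i$. Since $M_i$ is finitely presented, $\tau_i$ is finitely generated over $R_i[T]$. Since $JR_i=a_iR_i$, the element $a_i$ divides a power of $\varpi$ in $R_i$. Hence $\varpi^c\tau_i=0$ for some $c$.

Let $W\subseteq X_i$ be rational. In $A_W$ the element $a_i$ is a unit, the $a_j/a_i$ are power-bounded, and the image of $A_0$ is bounded. So $R_i$ maps into some ring of definition $D_0$ of $A_W$. Consider the exact sequence
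$$\tau_i\otimes_{R_i}D_0\to M_0\otimes_{A_0}D_0\to M_i\otimes_{R_i}D_0\to0 .$$
The last term is flat over $D_0$, so it has no $\varpi$-torsion. Thus $\varpi^c$ kills the $\varpi$-power torsion of the middle term, which is a model of $M_W$. $\square$

**Lemma 3.3.** *A finitely presented $A[T]$-module $M$ that is flat over $A$ has a resolution $0\to P_\ell\to\dots\to P_0\to M\to0$, with $P_\ell$ finite projective and the other $P_j$ finite free.*

*Proof.* By [EGA, 11.2.6], $M=M'\otimes_RA$ for a noetherian subring $R\subseteq A$ and a finite $R[T]$-module $M'$ that is flat over $R$. The Koszul complex of the operators $T_i\otimes1-1\otimes T_i$ on $R[T]\otimes_RM'$ is a resolution of $M'$ of length $n$ by flat $R[T]$-modules. As $R[T]$ is noetherian, $M'$ therefore has a resolution of the stated form. It stays exact after applying $-\otimes_RA$, because all its terms, including $M'$, are flat over $R$. $\square$

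**Proposition 3.4 (local to global).** *Let $A$ be sheafy, and let $M$ be a finitely presented $A[T]$-module that is flat over $A$. Then $M_W$ is torsion-bounded for every rational $W\subseteq X$, and the presheaf $W\mapsto\widehat{M_W}$ is acyclic.*

*Proof.* We induct on the length $\ell$ in Lemma 3.3.

For $M=A[T]$ the first assertion is clear. The presheaf is $W\mapsto A_W\langle T\rangle$, which is $\mathcal O_X$ if $n=0$ and is isomorphic to $c_0(\mathcal O_X)$ otherwise. It is acyclic by (F1) and (F2). Both assertions pass to finite direct sums and to direct summands. This settles $\ell=0$.

For $\ell>0$, take an exact sequence $0\to N\to P\to M\to0$, where $P$ is finite free and $N$ has a shorter resolution. Since $M$ is flat over $A$, so is $N$, and the sequence stays exact over every $A_W$. The induction hypothesis applies to $N$.

Fix $W$ and put $W_i=W\cap X_i$, with $X_i$ as in Lemma 3.2 for $M$. Consider the commutative square
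$$\begin{array}{ccc}\widehat{N_W}&\longrightarrow&\widehat{P_W}\\ \downarrow&&\downarrow\\ \prod_i\widehat{N_{W_i}}&\longrightarrow&\prod_i\widehat{P_{W_i}}.\end{array}$$
By acyclicity for $N$, the left map is injective with closed image, so it is an embedding by (F1). The bottom map is an embedding by Lemmas 3.1 and 3.2. The right map is continuous. Therefore the top map is an embedding.

The topologies of $N_W$ and $P_W$ are pulled back from their completions, so $N_W\to P_W$ is an embedding. By Lemma 3.1, $M_W$ is torsion-bounded. By (F1), the sequence
$$0\to\widehat{N_W}\to\widehat{P_W}\to\widehat{M_W}\to0$$
is exact for every $W$. The first two presheaves are acyclic, hence so is the third. $\square$

Taking $W=X$ proves **(a)⇒(b)**. Taking $C=A$ proves **(c)⇒(a)**. We use (b) in the following form.

**Lemma 3.5.** *Assume* (b). *Let $C$ be a finitely presented $A$-algebra with generating tuple $t$. Let $h\in C$ be a nonzerodivisor such that $C/hC$ is flat over $A$. Then there is an $N$ such that*
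$$z\in C,\quad hz\in\varpi^NC_0\quad\Longrightarrow\quad z\in C_0 .$$
*In particular, multiplication by $h$ is an embedding $\widehat C_t\to\widehat C_t$.*

*Proof.* Apply Lemma 3.1 to $0\to C\xrightarrow{h}C\to C/hC\to0$. $\square$

For $h\in C_0$, the lemma says that $C_0/hC_0$ has bounded $\varpi$-torsion. This is the condition defining a bounded prism, with $\varpi$ in place of $p$. By [Ye, Theorem 0.5] it makes the sequence $(h,\varpi)$ weakly proregular.

**Proof of (b)⇒(c).** By (F3), every rational localization of $\widehat C_t$ is again a ring of the kind in (c). By (F2), it therefore suffices to prove that the Laurent sequence of $\widehat C_t$ is exact for each $f$. After a perturbation we may assume $f\in C$. The Laurent sequence is then the completion of the exact sequence
$$0\to C\to C\oplus C[1/f]\to C[1/f]\to0,$$
whose terms are topologized by $C_0$, by $C_0[f]\oplus C_0[1/f]$, and by $C_0[f,1/f]$. The second map is open, since it sends the second of these subgroups onto the third.

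By (F1), it remains to show that the first map is an embedding (compare [BV, Lemma 2]). That is, we must bound the set of $z\in C_0[f]$ whose image in $C[1/f]$ lies in $C_0[1/f]$.

For such a $z$, choose polynomials $p,q$ over $C_0$ with $z=p(f)$ in $C$ and $z=q(1/f)$ in $C[1/f]$. Since $C[1/f]=C[S^{-1}]/(1-fS^{-1})$, we can write
$$z-p(S)=(S-f)u,\qquad z-q(S^{-1})=(S-f)v,$$
with $u\in C[S]$ and $v\in S^{-1}C[S^{-1}]$. Thus
$$(S-f)(u-v)=q(S^{-1})-p(S)\in C_0[S^{\pm1}].$$

The element $S-f$ is a nonzerodivisor of $C[S^{\pm1}]$, and the quotient $C[1/f]$ is flat over $A$. Lemma 3.5, for the tuple $(t,S,S^{-1})$, gives $u-v\in\varpi^{-N}C_0[S^{\pm1}]$ with $N$ independent of $z$. The constant term of $u-v$ is $u(0)$. Hence
$$z=p(0)-fu(0)\in C_0+\varpi^{-N}fC_0,$$
which is a bounded set. This proves Theorem A. $\square$

## 4. Proof of Theorem B

In this section $A$ is stably uniform. It is sheafy by [BV, Theorem 7], so Theorem A and Lemma 3.5 apply to $A$ and to all its rational localizations.

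For $C$ flat and finitely presented, let $Y(C,t)$ be the adic spectrum of $\widehat C_t$, with the smallest ring of integral elements containing $A^+$ and $t$. By Theorem A,
$$(\operatorname{Spec}C)^{\rm an}=\bigcup_m Y(C,\varpi^mt)$$
is an adic space. It represents the functor $Z\mapsto\operatorname{Hom}_A(C,\mathcal O(Z))$ on adic spaces over $X$. Hence it does not depend on $t$, and $(\operatorname{Spec}C[1/g])^{\rm an}$ is its open subspace $\{g\ne0\}$.

### 4.1. An obstruction sheaf

Let $Y$ be the adic spectrum of a sheafy Tate $A$-algebra. For rational $U\subseteq Y$ put
$$\Phi(U)=\mathcal O(U)^{\mathbb N}/c_0(\mathcal O(U)).$$
By (F1) and (F2) this presheaf is acyclic, so it defines a sheaf of $\mathcal O_Y$-modules with these sections on rational subsets.

Let $\mathcal N(U)\subseteq\Phi(U)$ consist of the classes of sequences $(z_k)$ such that, for each $m$, we have $|z_k|\le|\varpi|^m$ on $U$ for all large $k$. This condition can be checked on a finite covering, so $\mathcal N$ is a sheaf of $\mathcal O_Y$-modules. Moreover,
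$$\mathcal N(U)=0\iff\mathcal O(U)\text{ is uniform}.\tag{1}$$
Indeed, uniformity is equivalent to boundedness of $\mathcal O^+(U)$, which clearly implies $\mathcal N(U)=0$. If $\mathcal O^+(U)$ is unbounded, choose $a_k\in\mathcal O^+(U)$ with $\varpi^ka_k$ outside a fixed ring of definition. Then $(\varpi^ka_k)$ is a nonzero section.

So stable uniformity is equivalent to $\mathcal N=0$. The construction is compatible with restriction to rational subsets, and hence defines $\mathcal N$ on every adic space over $X$.

**Lemma 4.1.** *Let $E$ be a uniform Tate $A$-algebra.*

1. *$E\langle S\rangle$ is uniform.*
2. *Let $F\in E[Z]$ be monic, and let $B=E[Z]/(F)$, with its topology as a finite free $E$-module. Then $F'\cdot B^\circ$ is bounded.*

*Proof.* (1) Evaluate a power-bounded series at the Gauss norm over each rank one point of $\operatorname{Spa}E$. This shows that its coefficients have absolute value at most $1$ at those points. By (F6) they lie in the bounded set $\varpi^{-1}E^\circ$.

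(2) Let $z\in B^\circ$. At a rank one point of $\operatorname{Spa}E$, the element $\operatorname{Tr}_{B/E}(z)$ is the sum of the values of $z$ at the roots of $F$, so it has absolute value at most $1$. By (F6), $\operatorname{Tr}(B^\circ)$ is bounded.

Let $\zeta\in B$ be the class of $Z$, and write $F(Z)=(Z-\zeta)\sum_jb_jZ^j$ in $B[Z]$. Euler's identity states that
$$F'(\zeta)\,z=\sum_j\operatorname{Tr}(b_jz)\,\zeta^j\qquad(z\in B).$$
It suffices to check this for the generic split polynomial, where it is Lagrange interpolation. Since $\varpi^mb_j\in B^\circ$ for large $m$, the claim follows. $\square$

### 4.2. Extension by zero

Let $\pi:Y\to X$ be a spectral map of spectral spaces. For $V\subseteq Y$ write $V_W=V\cap\pi^{-1}(W)$ and $V_x=V\cap\pi^{-1}(x)$. A point counts as a generalization of itself.

Let $\mathcal G$ be an abelian sheaf on $Y$, let $V$ be a quasi-compact open subset, and let $0\ne s\in\mathcal G(V)$ have support $\Sigma$. The set $\pi(\Sigma)$ is nonempty and pro-constructible, hence spectral. So it contains a point $x$ with no proper generalization in $\pi(\Sigma)$. Call such a point *extremal for $s$*.

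**Lemma 4.2.** *Let $x$ be extremal for $s$. Let $L\subseteq Y$ be a quasi-compact open subset such that*

- **(i)** *every point of $V$ lying over a generalization of $x$ belongs to $L$;*
- **(ii)** *$V_x$ is stable under specialization inside $L_x$.*

*Then, for every sufficiently small open neighbourhood $W$ of $x$, we have $V_W\subseteq L_W$, and $s|_{V_W}$ is nonzero and extends to $L_W$.*

*Proof.* Consider the pro-constructible set
$$\Delta=(V\setminus L)\cup\big((\overline\Sigma\cap L)\setminus V\big).$$
We claim that no point of $\Delta$ lies over a generalization of $x$. For the first piece this is (i).

Let $y'\in\overline\Sigma\cap L$ lie over a generalization of $x$. As $\Sigma$ is pro-constructible, $y'$ is a specialization of some $y\in\Sigma$ [SP, Tag 0903]. Extremality forces $\pi(y)=x$, and hence $\pi(y')=x$. By (ii), $y'\in V$. This proves the claim.

The generalizations of $x$ form the intersection of its quasi-compact open neighbourhoods. By compactness of the constructible topology, $\Delta_W=\emptyset$ for all small $W$. Then $L_W$ is the union of the open sets $V_W$ and $L_W\setminus\overline\Sigma$. Glue $s$ on the first to $0$ on the second. Finally, $s|_{V_W}\neq0$ because $x\in\pi(\Sigma)$. $\square$

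### 4.3. Standard étale algebras

**Proposition 4.3.** *Let $F\in A[Z]$ be monic and $Y=(\operatorname{Spec}A[Z]/(F))^{\rm an}$. Then $\mathcal N$ vanishes on the open subset $\{F'\ne0\}$ of $Y$.*

*Proof.* The space $Y$ is affinoid, and $\mathcal O(Y_W)=A_W[Z]/(F)$ for rational $W\subseteq X$.

The fibres of $Y\to X$ contain no proper specializations. Indeed, by (F6), a specialization in a fibre gives valuation rings $O'\subseteq O$ of a finite field extension, both extending the same valuation ring $k^+$. Then $O'/\mathfrak m_O$ is a valuation ring of $O/\mathfrak m_O$ containing the residue field of $k^+$. Since $O/\mathfrak m_O$ is algebraic over that field, $O'=O$.

Suppose $0\neq s\in\mathcal N(V)$, where $V\subseteq\{F'\ne0\}$ is rational. Lemma 4.2, with $L=Y$, gives a rational $W$ such that $s|_{V_W}$ is nonzero and extends to $Y_W$. By Lemma 4.1(2), $F'$ kills $\mathcal N(Y_W)$. But $F'$ is invertible on $V$, a contradiction. $\square$

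### 4.4. The disc

**Proposition 4.4.** *$A\langle T\rangle$ is stably uniform, for a single variable $T$.*

*Proof.* Suppose not. By (F3) there are a rational subset
$$V=\{|T|\le1,\ |f_1|,\dots,|f_r|\le|g|\},\qquad f_i,g\in A[T],\quad f_1=\varpi^N,$$
and a section $0\ne s\in\mathcal N(V)$. Let $x\in X$ be extremal for $s$. Let $\mathfrak p\subseteq A$ be its support, $k=\operatorname{Frac}(A/\mathfrak p)$, and $(k^+,\mathfrak m)$ its valuation ring. Bars denote images in $k[T]$. Since $V_x\ne\emptyset$, we have $\bar g\ne0$.

We will construct an $L$ satisfying (i) and (ii), with $\mathcal N(L_W)=0$ for all small rational neighbourhoods $W$ of $x$. This contradicts Lemma 4.2.

*Step 1: a rational function.* Put
$$R=k^+[T,\bar f_1/\bar g,\dots,\bar f_r/\bar g]\subseteq k(T).$$
Any two elements of $R$ satisfy a nonzero polynomial relation over $k$. Dividing by a coefficient of largest absolute value gives a relation over $k^+$ that is nonzero modulo $\mathfrak m$. So the finitely generated $k^+/\mathfrak m$-algebra $R/\mathfrak mR$ has no two algebraically independent elements. By Noether normalization there is $w\in R$ such that
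$$R/\mathfrak mR\ \text{ is integral over the image of }k^+[w].\tag{2}$$

Replace $w$ by $w+\varpi T^e$, where $e$ is a large integer that is nonzero in $k$. This preserves (2), since $\varpi\in\mathfrak m$. Now $w=\bar P/\bar Q$, with $\bar P,\bar Q\in k[T]$ coprime, $\bar P$ monic, and $\deg\bar P-\deg\bar Q=e$. Comparing leading coefficients shows that $\bar P'\bar Q-\bar P\bar Q'\ne0$.

Lift $\bar P,\bar Q$ to polynomials $P,Q\in A_{\mathfrak p}[T]$ of the same degrees, with $P$ monic. By Nakayama's lemma, $(P,Q)$ is the unit ideal. Also, $H=P'Q-PQ'$ has a unit coefficient. These data and properties spread out to $A[1/a]$ for some $a\notin\mathfrak p$. Choose a rational neighbourhood $X'$ of $x$ on which $a$ is invertible.

*Step 2: the set $L$.* The polynomial $F=P(T)-SQ(T)$ is monic in $T$. Choose $m\geq0$ so large that $\varpi^{m\deg P}F$, written as a monic polynomial in $\varpi^mT$, has coefficients in $A_{X'}^\circ[S]$. Let
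$$L=\{|\varpi^mT|\le1,\ |P|\le|Q|\}.$$
Both $L$ and $V_{X'}$ are rational subsets of the disc $\{|\varpi^mT|\le1\}$ over $X'$. We will apply Lemma 4.2 to this disc and to $s|_{V_{X'}}$, for which $x$ is still extremal.

Let $W\subseteq X'$ be rational, and put
$$C=A_W[S,T]/(F)=A_W[T,1/Q],\qquad S=P/Q .$$
Then $B=\mathcal O(L_W)$ is the completion of $C$ for the tuple $(S,\varpi^mT)$. By the choice of $m$, we have $B=A_W\langle S\rangle[T]/(F)$, with its topology as a finite free $A_W\langle S\rangle$-module.

Put $h=\partial F/\partial T$. By Lemma 4.1, $hB^\circ$ is bounded. In $C$ we have $h=H/Q$, which is a nonzerodivisor on every fibre over $\operatorname{Spec}A_W$. By (F5) and Lemma 3.5, multiplication by $h$ is an embedding on $B$. So $B^\circ$ is bounded, and $\mathcal N(L_W)=0$.

*Step 3: condition (i).* Let $y\in V$ lie over a generalization of $x$. By (F6), $y$ induces a valuation on $k[T,1/\bar g]$ that is at most $1$ on $k^+$, and hence on $R$. As $\bar P=w\bar Q$ with $w\in R$, we get $|P(y)|\le|Q(y)|$. Thus $y\in L$.

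*Step 4: condition (ii).* Let $y\in V_x$ specialize to $y'\in L_x$. Let $O'\subseteq O$ be the valuation rings of $y'$ and $y$ in their common residue field.

The ring $R$ maps into $O$. Since $y$ lies over $x$, the ideal $\mathfrak mR$ maps into $\mathfrak m_O$, which is contained in $O'$. Since $y'\in L_x$, the ring $k^+[w]$ maps into $O'$. By (2), the image of $R$ is therefore integral over $O'$, so it lies in $O'$. This says that $y'\in V$. $\square$

### 4.5. The general case

**Smooth algebras.** Let $C$ be smooth over $A$. By the local structure of smooth and étale algebras [SP, Tags 054L and 00UE], $\operatorname{Spec}C$ is covered by principal open subsets isomorphic to
$$\operatorname{Spec}\big(A[T_1,\dots,T_d][Z]/(F)\big)[1/g],$$
where $F$ is monic in $Z$ and $\partial F/\partial Z$ is invertible on the subset.

By Proposition 4.4 and induction, each ring $A\langle\varpi^mT_1,\dots,\varpi^mT_d\rangle$ is stably uniform. Proposition 4.3, applied over these rings, shows that $\mathcal N$ vanishes on the analytification of each of our open subsets. So $\mathcal N=0$ on $(\operatorname{Spec}C)^{\rm an}$. By (1), $\widehat C_t$ is uniform for every $t$.

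**Geometrically reduced fibres.** Let $C$ be as in Theorem B. The hypotheses pass to $C[1/g]$, so by (F3) it suffices to show that $\widehat C_t$ is uniform. We use twice that a Tate $A$-algebra which embeds in a uniform one is uniform.

The smooth locus of $\operatorname{Spec}C\to\operatorname{Spec}A$ is dense in every fibre, because the fibres are geometrically reduced. It is also quasi-compact. Indeed, $C$ descends to a flat algebra of finite type over a noetherian subring [EGA, 11.2.6], and the smooth locus of a flat finitely presented morphism commutes with base change. Write this locus as $D(h_1)\cup\dots\cup D(h_r)$.

Since $\widehat C_t$ embeds in $\widehat C_t\langle U_1,\dots,U_r\rangle$, we may replace $(C,t)$ by $(C[U],(t,U))$. Put $h=\sum_jh_jU_j$. Then $C[1/h]$ is smooth over $A$. Moreover, $h$ lies in no minimal prime of any fibre, and the fibres are reduced, so $h$ is a nonzerodivisor on every fibre.

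By (F5) and Lemma 3.5, we have $C\subseteq C[1/h]$, and for some $N$ the element $u=\varpi^{-N}h$ satisfies
$$z\in C,\quad uz\in C_0\quad\Longrightarrow\quad z\in C_0.\tag{3}$$

We claim that $C\cap C_0[u^{-1}]=C_0$. Let $z=\sum_{j=0}^ma_ju^{-j}$ lie in $C$, with $a_j\in C_0$, and induct on $m$. The case $m=0$ is trivial. For $m>0$, the element
$$u(z-a_0)=\sum_{j=1}^ma_ju^{-(j-1)}$$
lies in $C$, hence in $C_0$ by induction. By (3), $z\in C_0$.

The claim shows that $\widehat C_t$ embeds in the completion of $C[1/h]$ for the tuple $(t,u^{-1})$. That completion is uniform by the smooth case. This proves Theorem B. $\square$

## 5. Proof of Corollary C

Tate algebras are the case $C=A[T]$, $t=T$ of Theorems A and B.

If $C$ is finite locally free, choose module generators $t_i$ and multiply them by a power of $\varpi$ so that they become integral over $A_0$. Then $C_0$ is a finite $A_0$-module, and $\widehat C_t$ is $C$ with its natural topology. This gives (1) and (2).

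An analytic adic space is covered by spectra of sheafy Tate rings. A preadic space that is étale or smooth over it is covered by spectra of rings obtained from these in finitely many steps. Each step is a rational localization, a finite étale extension, or the formation of a Tate algebra. Every such step preserves sheafiness, which gives (3). $\square$

In particular, smooth morphisms of analytic adic spaces admit arbitrary base change within analytic adic spaces. The hypothesis "stably adic" of [KL, Definition 8.2.19] also holds automatically, for example in the étale descent theorem for vector bundles [KL, Theorem 8.2.22].

## References

- [BiT] C. Birkbeck, A. Torzewski, *Uniform sheafy Tate rings that are not stably uniform*, preprint.
- [Bo] N. Bourbaki, *Algèbre commutative*.
- [BV] K. Buzzard, A. Verberkmoes, *Stably uniform affinoids are sheafy*, J. reine angew. Math. 740 (2018).
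- [EGA] A. Grothendieck, J. Dieudonné, *Éléments de géométrie algébrique* IV₃, Publ. Math. IHÉS 28 (1966).
- [He] T. Henkel, *An open mapping theorem for rings with a zero sequence of units*, preprint, 2014.
- [HK] D. Hansen, K. S. Kedlaya, *Sheafiness criteria for Huber rings*, preprint.
- [Ho] S. Howe, *Inscription, twistors, and p-adic periods*, arXiv:2508.11589.
- [Hu1] R. Huber, *Continuous valuations*, Math. Z. 212 (1993).
- [Hu2] R. Huber, *A generalization of formal schemes and rigid analytic varieties*, Math. Z. 217 (1994).
- [KL] K. S. Kedlaya, R. Liu, *Relative p-adic Hodge theory: foundations*, Astérisque 371 (2015).
- [Mi] T. Mihara, *On Tate's acyclicity and uniformity of Berkovich spectra and adic spectra*, Israel J. Math. 216 (2016).
- [NS] K. Nakazato, K. Shimomoto, *Finite étale extension of Tate rings and decompletion of perfectoid algebras*, arXiv:2002.03511.
- [RG] M. Raynaud, L. Gruson, *Critères de platitude et de projectivité*, Invent. Math. 13 (1971).
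- [SP] *The Stacks Project*.
- [SW] P. Scholze, J. Weinstein, *Berkeley lectures on p-adic geometry*, Ann. of Math. Studies 207 (2020).
- [Ye] A. Yekutieli, *Weak proregularity, derived completion, adic flatness, and prisms*, J. Algebra 583 (2021).
- [Za1] B. Zavyalov, *Sheafiness of strongly rigid-noetherian Huber pairs*, arXiv:2102.02776.
- [Za2] B. Zavyalov, *Almost coherent modules and almost coherent sheaves*, Mem. Eur. Math. Soc.
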